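# Nearby Lagrangian cocores and the double loop space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A nearby Lagrangian cocore $L$ in a Weinstein sector of dimension $2n$ defines a class $\alpha_L\in\pi_n(X)$, where $X$ is the subcritical part. Asplund, Deshmukh and Pieloch proved that the image of $\alpha_L$ in the top cells of $X$ vanishes, in a stable range and given Maslov data. We constrain $\alpha_L$ itself, for every $n\ge3$. With no hypotheses, $\alpha_L$ has finite order, involving only primes $\le n/2$, and it vanishes for $n\le4$. This answers a question of Ekholm and Smith. If $X$ is stably polarizable, $\alpha_L$ is stably null-homotopic. We also extend the top-cell theorem beyond the stable range and remove its Maslov hypothesis on $L$.

## 1. Introduction

### 1.1 Setting

Let $(X,\lambda)$ be a connected Liouville manifold of finite type and dimension $2n\ge6$. Fix a Darboux chart $(\mathbb R^{2n-1},\ker(dz-p\,dq))\hookrightarrow\partial_\infty X$. The *standard unknot* $\Lambda$ is the Legendrian sphere in this chart with front $z=\pm(1-|q|^2)^{3/2}$. A *filling* is a connected, properly embedded exact Lagrangian $L\subset X$ that equals the cone over $\Lambda$ outside a compact set.

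The symplectization $\mathcal U\subset X$ of the chart is contractible. Truncating $L$ and capping it with a disc mapped into $\mathcal U$ gives a closed manifold $\widehat L$ and a map $\widehat L\to X$. We will see that $\widehat L$ is a homotopy sphere. So we obtain a class, defined up to sign,
$$\alpha_L\in\pi_n(X).$$

A *nearby Lagrangian cocore* in a Weinstein sector is an exact Lagrangian that misses all cocores and equals a shifted cocore at infinity. By [ADP, Lemma 4.9 and Remark 1.9(i)], it gives a filling in the subcritical part $X$, and $\alpha_L$ is the class of the map $L/\partial_\infty L\to\operatorname{Core}X$ studied there. If $X$ is a sector, we replace it by its convex completion [GPS, §2.7], a homotopy equivalent Liouville manifold containing it. Thus all results below apply to nearby cocores.

As in [ADP], $O\langle j\rangle$ is the $(j-1)$-connected cover of $O$, and $MO\langle j\rangle$ is its Thom spectrum.

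### 1.2 Previous results

Ekholm and Smith [ES] treated nearby fibres in $T^*\mathbb R^n$, where $X\simeq S^{n-1}$. They proved $\alpha_L=0$ for $n\ge4$, and a stable version for complements of round spheres in $\mathbb R^n$. For $n=3$ they showed that the Hopf invariant of $\alpha_L$ is even, and left open whether it is zero.

The strongest general result I know is the following.

> **Theorem** (Asplund–Deshmukh–Pieloch [ADP, Theorem 1.6]). Let $L$ be a nearby cocore in a Weinstein sector whose subcritical handles have index $\le n-k$, with $k\ge1$. Assume that $n\ge2k+2$, that the sector has $MO\langle k+1\rangle$-Maslov data, and that $L$ has relative $MO\langle k+1\rangle$-Maslov data. Then $\alpha_L$ maps to zero in $\operatorname{Core}X/(\operatorname{Core}X)_{n-k-1}\simeq\bigvee S^{n-k}$.

Contractibility of fillings is known in many cases [CDGG, KK, ADP, Sh]. We include a short proof because we need it without hypotheses.

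### 1.3 New results

Let $\Omega^2_0X$ be the base component of the double loop space. Let $\xi$ be the stable vector bundle classified by
$$\Omega^2_0X\xrightarrow{\ \Omega^2TX\ }\Omega^2BU\longrightarrow\Omega^2B(U/O)\simeq\Omega(U/O)\xrightarrow{\ \mathrm{ind}\ }\mathbb Z\times BO .$$
Here $\mathrm{ind}$ sends a loop of Lagrangian subspaces to the index of $\bar\partial$ on the disc with that boundary condition.

If $X$ is stably polarizable, that is, if $TX$ lifts to $BO$, then $\xi$ is trivial. This includes the subcritical parts of cotangent bundles. For a commutative ring spectrum $R$, the $R$-Maslov data of [ADP] is a null-homotopy of $X\to B(U/O)\to B^2\mathrm{Pic}(R)$. Looping twice shows that it makes $\xi$ $R$-orientable.

In the theorems, $L$ is any filling in any $X$ as in §1.1. We do not assume that $X$ is Weinstein.

**Theorem A.**

1. The class $\alpha_L$ has finite order, and every prime dividing its order is at most $n/2$.
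2. If $n\le4$, then $\alpha_L=0$. The same holds if $n=5$ and $w_2(\xi)=0$.
3. If $\pi_i(X)=0$ for $3\le i\le\lceil n/2\rceil+1$, then $\alpha_L=0$.

Call a pair $(n,k)$ *admissible* if at least one of the following holds:

- $n\ge2k+2$;
- $k\le5$;
- $n\ge2k$ and $k\notin\{10,14,18,\dots\}$.

**Theorem B.**

1. If $\xi$ is $R$-orientable, the Hurewicz image of $\alpha_L$ in $\widetilde R_n(X)$ vanishes. So does that of its double adjoint in $\widetilde R_{n-2}(\Omega^2_0X)$. In particular, if $X$ is stably polarizable, then $\alpha_L$ is stably null-homotopic.

Now let $k\ge0$, suppose $\xi$ is $MO\langle k+1\rangle$-orientable, and let $h\colon X\to Y$ be any map.

2. Suppose $\pi_i(Y)=0$ for $3\le i<n-k$. Then $h_*\alpha_L$ vanishes after localization at each prime $p$ with $(p-1)n\ge p(k+1)$. In particular it is zero if $n\ge2k+2$, and its order is a power of two if $2n\ge3k+3$.
3. Suppose $Y$ is a finite wedge of spheres of dimensions $\ge\max(2,n-k)$. Then $h_*\alpha_L=0$ whenever $(n,k)$ is admissible.

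Taking $h$ to be the top-cell quotient recovers the theorem of [ADP] without its hypothesis on $L$. It also extends that theorem to all admissible pairs. For $k\le5$ no restriction on $n$ remains. (If $n-k\le1$, the quotient has no higher homotopy groups.)

Both theorems follow from one geometric statement.

**Theorem C.** The manifold $\widehat L$ is a homotopy sphere. There are a compact connected orientable $(n-1)$-manifold $W$ with $\partial W=S^{n-2}$ and a map $\phi\colon W\to\Omega^2_0X$ such that

- $\phi|_{\partial W}$ is the double adjoint of $\pm\alpha_L$;
- $TW$ is stably isomorphic to $\phi^*\xi$.

In the next corollary, cotangent bundles of closed manifolds are given a handle decomposition with one critical handle.

**Corollary D.** For every nearby cocore, the whole map $L/\partial_\infty L\to\operatorname{Core}X$ is null-homotopic in each of the following cases.

- (a) The Weinstein sector has dimension $6$ or $8$, or it has dimension $10$ and is stably polarizable. In particular, the Hopf invariant in the question of [ES] is zero.
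- (b) The sector is stably polarizable and $\pi_i(X)=0$ for $3\le i\le\lceil n/2\rceil$. This includes $T^*\mathbb{CP}^m$ for all $m\ge2$.
- (c) The sector is $T^*Q$, where $Q$ is a closed $(m-1)$-connected $2m$-manifold with $m\ge3$ and $m\notin\{10,14,18,\dots\}$, or $Q=S^a\times S^b$ with $3\le a,b\le5$.

In case (c), suppose $L$ is given, as in [ES], by an embedding of $\mathbb R^n$ that agrees with that of the shifted cocore outside a compact set. Then the two embeddings are smoothly isotopic, with compact support, in the complement of the missed fibre.

Unknotting in the complement of a fibre for products of spheres is left open in [ADP, §5.1].

### 1.4 Limits, and sources of the method

I do not prove that $\alpha_L=0$ in general. Isotopy is claimed only where $X$ is $2$-connected, as required by the form of Haefliger's theorem used below.

The proof closes $L$ up to an embedded Lagrangian modelled on Polterovich's $S^{n-1}\times S^1$ [Po], and studies its holomorphic discs of least area. Several ideas come from earlier work:

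- Closing up a filling and using index bundles is the approach of [ES].
- Obtaining a degree one evaluation map from a product region is the Eliashberg–Floer–McDuff method [McD]; see also [KK].
- Maslov two discs were used to constrain fundamental groups by Fukaya [Fu] and Damian [Dam], and to study linking by Dimitroglou Rizell and Evans [DE].

The new step is to read the moduli space as a null-bordism in $\Omega^2X$. No gluing theorem or Fukaya category is needed.

## 2. Closing up the filling

On $\mathcal U=\{t>0\}\times\mathbb R^{2n-1}$ we have $\lambda=t(dz-p\,dq)$, and the Liouville flow rescales $t$. Let $\mathbb H=\{(q,t):t>0\}$. Identify $\mathcal U$ with $T^*\mathbb H$ by sending $(t,q,p,z)$ to the covector $tp\,dq+z\,dt$ at $(q,t)$. Then $\lambda=d(tz)-\lambda_{\rm can}$.

Let $\rho\colon\mathbb H\to\mathbb R$ be smooth, and let $\gamma\subset T^*\mathbb R=\{(s,y)\}$ be an embedded curve lying over regular values of $\rho$. Put
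$$\rho^*\gamma=\{\,y\,d\rho_x:\ x\in\mathbb H,\ (\rho(x),y)\in\gamma\,\}.$$
In local coordinates whose last coordinate is $\rho$, this is the product of the zero section with $\gamma$. So it is an embedded Lagrangian. The cone over $\Lambda$ consists of the covectors $\pm d\big(t(1-|q|^2)^{3/2}\big)$. It therefore equals $\rho_0^*\gamma_0$, where
$$\rho_0=t^{2/3}(1-|q|^2),\qquad\gamma_0=\{4y^2=9s\}.$$

Choose a smooth convex function $g(t)$ that vanishes for $t\le27$ and is affine with positive slope for large $t$. Put $\rho=\rho_0-g(t)$. Since $t^{2/3}-g(t)$ is strictly concave, $\rho$ has exactly one critical point $(0,t_*)$. It is a maximum, with $t_*>27$ and value greater than $9$.

Choose a smooth embedded circle $\gamma\subset[0,3]\times\mathbb R$ that agrees with $\gamma_0$ over $[0,2]$, has two points over each $s\in(0,3)$, and has one point over each endpoint. Define
$$K=\rho^*\gamma\cap\{t\ge1\}.$$
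This is a compact Lagrangian that equals the cone over $\Lambda$ for $1\le t\le2$.

**A product region.** For small $\delta$, the functions $(q,\rho)$ identify $\{|q|<\delta,\ t>t_*,\ -1<\rho<4\}$ with $\{|q|<\delta\}\times(-1,4)$. Identify $T^*\{|q|<\delta\}$ with $\mathbb C^{n-1}$ by the cotangent lift of a radial diffeomorphism. Identify $T^*(-1,4)$ symplectically with $\mathbb C$ so that $\gamma$ becomes a round circle $\{|\zeta|=r\}$.

We obtain a symplectic chart $\mathbb C^{n-1}_w\times\mathbb C_\zeta\subset\mathcal U$ that meets $K$ exactly in $\mathbb R^{n-1}\times\{|\zeta|=r\}$. Fix $N>2r+1$, let $B\subset\mathbb R^{n-1}$ be the closed unit ball, and put
$$\Pi=\{|w|\le2N,\ |\zeta|\le2N\},\qquad T=B\times\{|\zeta|=r\}\subset K.$$

**The topology of $K$.** The set $\{\rho\ge0,\ t\ge1\}$ is a closed ball, rotationally symmetric about the $t$-axis. The set $\{\rho\ge3\}$ is a rotationally symmetric ball in its interior. Hence $\{0\le\rho\le3,\ t\ge1\}$ is a spherical shell, and $\{t=1\}$ cuts out a disc in its outer boundary.

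The manifold $K$ is the double of this shell along the rest of its boundary. So $K$ is $S^{n-1}\times S^1$ minus an open ball. The tube $T$ is the double of a tube joining the two boundary spheres, so it corresponds to $D^{n-1}\times S^1$.

**The closed Lagrangian.** The compact set $K\cup\Pi$ misses the core of $X$. The backward Liouville flow does not change the homotopy class of $\widehat L\to X$. After applying it, we may assume
$$L=L_0\cup(\{t\ge1\}\times\Lambda),\qquad L_0\cap(K\cup\Pi)=\partial L_0=\{1\}\times\Lambda,$$
with $L_0$ compact and conical near its boundary. Then $\overline L=L_0\cup K$ is a closed embedded Lagrangian with $\overline L\cap\Pi=K\cap\Pi$. There is a homeomorphism
$$\overline L\cong\widehat L\,\#\,(S^{n-1}\times S^1),\tag{1}$$
where the sum is formed away from $T=D^{n-1}\times S^1$.

Since $n\ge3$, we have $H_1(\overline L)=H_1(L_0)\oplus\mathbb Z$. Let $\theta\in H^1(\overline L;\mathbb Z)$ vanish on $H_1(L_0)$ and take the value $1$ on the circle factor of $T$. Exactness of $L$ gives
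$$[\lambda|_{\overline L}]=A\theta,\qquad A=\pi r^2.\tag{2}$$

## 3. Discs of least area

Let $D$ be the closed unit disc. By (2), every disc with boundary on $\overline L$ has area in $A\mathbb Z$.

Choose a Liouville domain $X^c$ with completion $X$ whose interior contains $\overline L\cup\Pi$. We use compatible almost complex structures $J$ that are standard on $\Pi$ and equal a fixed structure of contact type outside $\operatorname{int}X^c$. By the maximum principle, all $J$-holomorphic discs with boundary on $\overline L$ lie in $X^c$.

For $x\in\mathbb R^{n-1}$ with $|x|\le2N$ there is a *standard disc* $u_x(z)=(x,rz)$, of area $A$. Its linearized operator is a sum of standard $\bar\partial$-operators on line bundles, with Maslov indices $0,\dots,0,2$. It is therefore surjective, of index $n+2$.

**Lemma 3.1.** A $J$-holomorphic disc $u\colon(D,\partial D)\to(X,\overline L)$ of area $A$ is a reparametrized standard disc if either $u(D)\subset\Pi$ or $u(\partial D)$ meets $T$.

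*Proof.* If $u(D)\subset\Pi$, then $w\circ u$ is holomorphic with real boundary values, hence constant. The map $\zeta\circ u/r$ is a Blaschke product of degree one. So $u$ is standard.

Now suppose $u(z_0)\in T$ with $z_0\in\partial D$. We use Lelong's inequality: a nonconstant proper holomorphic curve through the centre of a Euclidean ball of radius $a$ has area at least $\pi a^2$.

The disc $u$ misses the set $\{|w|\le N,\ |\zeta|=N\}$. Indeed, the open ball of radius $N-r$ about a point of this set lies in $\Pi\setminus\overline L$, and $\pi(N-r)^2>A$.

Let $S$ be the component of $u^{-1}\{|w|<N,\ |\zeta|<N\}$ containing $z_0$. By the previous paragraph, $w\circ u\colon S\to\{|w|<N\}$ is proper. It is real on $S\cap\partial D$, so Schwarz reflection extends it to a proper holomorphic map on the double of $S$. The extension has area at most $2A$ and passes through a point of $B$. Since $\pi(N-1)^2>2A$, it is constant.

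Properness now makes $S$ compact. As $S$ is also open in $D$, we get $S=D$. Thus $u(D)\subset\Pi$. ∎

We use four standard facts about holomorphic discs with boundary on a closed embedded Lagrangian.

- **Decomposition** ([La]; see [BC, §3.2]). A disc is *simple* if its injective points form an open dense set. A nonconstant disc that is not simple has class $\sum m_i[v_i]$, where the $v_i$ are nonconstant holomorphic discs, $m_i\ge1$, and $\sum m_i\ge2$.
- **Transversality** ([MS, Chapter 3], [BC, §3]). For generic $J$ among those fixed outside a precompact open set, every simple disc meeting that set is regular.
- **Compactness** ([Fr]). Discs of bounded area in a compact set have subsequences converging to stable maps.
- **Orientability** ([FOOO, Theorem 8.1.1]). If the Lagrangian is spin, its regular moduli spaces of discs are orientable.

**Proposition 3.2.** There are a closed connected $(n-1)$-manifold $M$, containing $B$ as a smooth ball, and a smooth map $F\colon M\times D\to X$ restricting to $f\colon M\times S^1\to\overline L$, with these properties.

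1. $F(x,\cdot)=u_x$ for $x\in B$, and $f^{-1}(T)=B\times S^1$.
2. $f^*\theta=e$, the class pulled back from the generator of $H^1(S^1;\mathbb Z)$.
3. $TM\oplus\mathbb R^3$ is the index bundle of the family of bundle pairs $(F^*TX,f^*T\overline L)$. If $\overline L$ is spin, then $M$ is orientable.

*Proof.* Since $A$ is the least positive area, every holomorphic disc of area $A$ is simple. Those contained in $\Pi$ are standard, hence regular. All others meet $\operatorname{int}X^c\setminus\Pi$, so they are regular for generic $J$.

The group $G=\operatorname{Aut}(D)$ acts freely and properly on the space of these discs. The quotient is compact, because $X$ has no nonconstant holomorphic spheres and the area $A$ cannot be divided between two nonconstant discs. Let $M$ be the component of the quotient containing the standard discs. It is a closed manifold of dimension $(n+2)-3$, and $x\mapsto[u_x]$ embeds $B$ in it.

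Let $\widetilde M\to M$ be the principal $G$-bundle of parametrized discs. On the circle bundle $\widetilde M\times_G\partial D$, the pullback of $\theta$ under evaluation restricts to a generator on each fibre. By the Gysin sequence the Euler class vanishes. Since $G\simeq S^1$, the bundle $\widetilde M$ has a smooth section. This section defines $F$.

We have $f^*\theta=e+\theta_0$ with $\theta_0\in H^1(M;\mathbb Z)$. Rotating the discs by a map $M\to S^1$ representing $-\theta_0$ gives property 2.

Over $B$, the section differs from $x\mapsto u_x$ by a map $B\to G$. Extend this to a null-homotopic map $M\to G$ and correct the section by it. Property 2 is unaffected, and Lemma 3.1 gives property 1.

Finally, along the section, $T\widetilde M\cong TM\oplus\mathbb R^3$ is the kernel of a family of surjective Cauchy–Riemann operators. Together with the orientability theorem, this gives property 3. ∎

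## 4. Proof of Theorem C

**Step 1: $\widehat L$ is simply connected.** Lift $f$ to the connected cover of $\overline L$ corresponding to the image of $f_*$ on $\pi_1$. An interior point of $T$ is a regular value of $f$ with exactly one preimage. So one of its lifts has one preimage, and any other lift has none. The mod 2 degree is constant on a connected target, so the cover has one sheet.

Thus $f_*$ is onto. It follows that the circle factor of $T$ is a nontrivial central element of $\pi_1(\overline L)=\pi_1(\widehat L)*\mathbb Z$. This forces $\pi_1(\widehat L)=1$. In particular $\overline L$ is orientable.

**Step 2: $\widehat L$ is a homotopy sphere.** Let $\mathbb F$ be a field over which $M$ is orientable. Then $f$ has degree $\pm1$ over $\mathbb F$.

Suppose $H^i(\widehat L;\mathbb F)\ne0$ for some $0<i<n$. Poincaré duality and (1) give classes $a\in H^i(\overline L;\mathbb F)$ and $b\in H^{n-i}(\overline L;\mathbb F)$ with $ab\ne0$ and $a\theta=b\theta=0$. Then $(f^*a)e=(f^*b)e=0$. By the Künneth formula, both $f^*a$ and $f^*b$ are multiples of $e$. Hence $f^*(ab)=0$, which contradicts $\deg f=\pm1$.

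Apply this first with $\mathbb F=\mathbb F_2$. The collapse $\overline L\to S^{n-1}\times S^1$ is then an isomorphism on mod 2 cohomology, so $\overline L$ is spin by Wu's formula. Therefore $M$ is orientable, and the argument applies over every field. So $\widehat L$ is a simply connected homology sphere.

**Step 3: the map $\phi$.** Put
$$W=M\setminus\operatorname{int}B,\qquad L'=\overline L\setminus\operatorname{int}T,\qquad L^+=L'\cup_{\partial B\times S^1}(\partial B\times D).$$
Define $j\colon L^+\to X$ as the inclusion on $L'$ and as $F$ on $\partial B\times D$. By the description of $K$ in §2, $L^+$ is the union of $L_0$ with a ball, and $j$ maps that ball into $\mathcal U$. So $L^+$ is a homotopy sphere and $j$ represents $\pm\alpha_L$.

Fix $x_0\in\partial B$ and let $\ell=u_{x_0}|_{S^1}$. By (1) and Step 2, $\ell\colon S^1\to L'$ is a homotopy equivalence. By Proposition 3.2, $f$ maps $W\times S^1$ into $L'$ and $f^*\theta=e$. Hence $f|_{W\times S^1}$ is homotopic in $L'$ to $(v,z)\mapsto\ell(z)$.

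Extend this homotopy over $\partial W\times D$, through maps to $L^+$, starting from the inclusion. Compose with $j$, and extend over $W\times D$, through maps to $X$, starting from $F$. We end with a map $F'\colon W\times D\to X$ in which every disc has boundary $\ell$. Gluing each disc to $u_{x_0}$ defines
$$\phi\colon W\to\Omega^2X,\qquad\phi(v)=F'(v,\cdot)\cup_\ell u_{x_0}.$$

By construction, $\phi|_{\partial W}=\Omega^2j\circ\psi$ for a map $\psi\colon\partial W\to\Omega^2L^+$. We compute the degree of its adjoint $\partial W\times S^2\to L^+$ in the group $H_n(L^+)\cong H_n(L^+,L')$.

On one hemisphere the adjoint is homotopic, as a map of pairs, to the inclusion $\partial B\times(D,S^1)\to(L^+,L')$. This contributes a generator, by excision. On the other hemisphere it factors through $(D,S^1)$ and contributes zero, since $n\ge3$.

So $\psi$ generates $\pi_{n-2}(\Omega^2L^+)\cong\mathbb Z$, and $\phi|_{\partial W}$ is the double adjoint of $\pm\alpha_L$. Since $W$ and $\Omega^2L^+$ are connected, $\phi$ lands in $\Omega^2_0X$.

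**Step 4: the tangent bundle.** The families index is homotopy invariant. So $TW$ is stably the index bundle of the family $F'$ with boundary condition $\ell^*T\overline L$.

Trivialize $u_{x_0}^*TX$ unitarily. This turns $\ell^*T\overline L$ into a fixed loop $\tau$ of Lagrangian subspaces of $\mathbb C^n$. Trivialize $F'^*TX$ over $W\times D$, in agreement with the first trivialization over $W\times\{1\}$. Along $\{v\}\times S^1$ the two trivializations differ by a based loop $g_v$ in $U(n)$. With $S^2$ oriented appropriately, $g_v$ is the clutching loop of $\phi(v)^*TX$.

The boundary condition at $v$ is now $g_v\tau$. A path in $U(2n)$ from the identity to the swap of the two factors gives a homotopy, continuous in $v$,
$$g_v\tau\oplus\mathbb R^n=(g_v\oplus1)(\tau\oplus\mathbb R^n)\ \simeq\ (g_v\oplus1)(\mathbb R^n\oplus\tau)=g_v\mathbb R^n\oplus\tau .$$
The summands $\mathbb R^n$ and $\tau$ do not depend on $v$, so their index bundles are trivial. The family $g_v\mathbb R^n$ has index bundle $\phi^*\xi$ by definition. Thus $TW$ is stably isomorphic to $\phi^*\xi$. ∎

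## 5. Three lemmas in homotopy theory

We write $\pi^s_*$ for reduced stable homotopy and $E$ for suspension.

**Lemma 5.1.** Let $V=\Sigma Z$ be $c$-connected with $c\ge1$, and let $p$ be a prime with $n\le pc$. If $x\in\pi_n(V)$ is a suspension and vanishes in $\pi_n^s(V)_{(p)}$, then it vanishes in $\pi_n(V)_{(p)}$.

*Proof.* The Goodwillie tower $\{P_jV\}$ of the identity converges to $V$. It has $P_1V=\Omega^\infty\Sigma^\infty V$, and its layers are
$$D_jV=\Omega^\infty\big((\partial_j\wedge V^{\wedge j})_{h\Sigma_j}\big),$$
where $\partial_j$ is a wedge of $(1-j)$-spheres [Go, Jo]. So $D_jV$ is $jc$-connected, and $\pi_nV\to\pi_nP_{p-1}V$ is injective.

Let $x_j$ be the image of $x$ in $\pi_n(P_jV)_{(p)}$. We have $x_1=0$. Suppose $x_{j-1}=0$, where $2\le j\le p-1$. Then $x_j$ comes from $\pi_n(D_jV)_{(p)}$.

Choose an integer $d$ that is a primitive root mod $p$. Let $\mu\colon V\to V$ have degree $d$ on the suspension coordinate. Since $x$ is a suspension, $\mu_*x=dx$. Since $j<p$, the group $\pi_n(D_jV)_{(p)}$ is a quotient of $\pi_n(\partial_j\wedge V^{\wedge j})_{(p)}$, on which $\mu$ acts by $d^j$.

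Hence $(d^j-d)x_j=0$. The integer $d^j-d$ is prime to $p$, so $x_j=0$. By induction $x_{p-1}=0$. ∎

**Lemma 5.2.** Let $Z$ be a finite connected complex. If $\beta\in\pi_3(Z)$ is stably null, then $E^2\beta=0$.

*Proof.* Put $V=\Sigma^2Z$ and $\Gamma=\pi_3V=H_2(\Omega V)$. Since $V$ is $2$-connected, the kernel of $\pi_5V\to\pi_5^sV$ is generated by Whitehead products $[a,b]$ with $a,b\in\Gamma$ [Wh, Chapter XII]. We have $[a,a]=0$, because $S^3$ is an H-space. So $E^2\beta$ is the image of some $\kappa\in\Lambda^2\Gamma$.

By Samelson's formula, the adjoint of $[a,b]$ has Hurewicz image $ab-ba\in H_4(\Omega V)$, up to a universal sign. The Pontryagin product $\Gamma\otimes\Gamma\to H_4(\Omega V)$ is injective, by the James splitting. Antisymmetrization $\Lambda^2\Gamma\to\Gamma\otimes\Gamma$ is also injective, as one sees by writing $\Gamma$ as a sum of cyclic groups.

The adjoint of $E^2\beta$ factors through $E\beta$, which is zero in homology. Hence $\kappa=0$. ∎

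Call $x\in\pi_n(Y)$ *negligible* if its double adjoint $S^{n-2}\to\Omega^2_0Y$ is stably null. Then its single adjoint, and $x$ itself, are stably null too. Negligibility is preserved by any based map $\Omega^2_0Y\to\Omega^2_0Y'$.

**Lemma 5.3.** Let $(n,k)$ be admissible, and let $Y$ be a finite wedge of spheres of dimensions $\ge\max(2,n-k)$. Then every negligible $x\in\pi_n(Y)$ is zero.

*Proof.* By Hilton's theorem, $\Omega Y$ is a product of spaces $\Omega S^m$ with $m\ge\max(2,n-k)$. Each component of $x$ is negligible. Admissibility is preserved when $k$ decreases. So we may assume $Y=S^m$ and $n=m+k$. If $k\le m-2$, Freudenthal's theorem gives $x=0$. Assume from now on that $k\ge m-1$.

*The cases $m\le7$.* We use the groups and generators in [To]. The James–Hopf invariant $H$ is induced by a map $\Omega S^m\to\Omega S^{2m-1}$. So $H(x)$ is stably null whenever the single adjoint of $x$ is.

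- **$m=3$, $k\le5$.** For $k\le3$, stabilization is injective. For $k=4,5$ the groups have order two, with generators $\nu'\eta$ and $\nu'\eta^2$. Their Hopf invariants $\eta^2$ and $\eta^3$ are stably nonzero. This argument uses only that the single adjoint is stably null.

- **$m=2$, $k\le5$.** The equivalence $\Omega^2S^3\simeq\Omega^2_0S^2$ reduces this to $m=3$.

- **$m=4$, $k\le5$.** The class $H(x)$ lies in the stable range, so it is zero. Thus $x=Ey$ with $y\in\pi_{3+k}(S^3)$. Since $S^3$ is a retract of $\Omega S^4$, the single adjoint of $y$ is stably null. So $y=0$ by the case $m=3$.

- **$m=5$, $k=4,5$.** The groups have order two, with generators $\nu_5\eta$ and $\nu_5\eta^2$. The class $\nu_5$ has order $8$, so it is not a double suspension from $\pi_6(S^3)=\mathbb Z/12$. Its double adjoint is therefore nonzero in $\pi_6(\Omega^2S^5,S^3)\cong H_6(\Omega^2S^5)$. Snaith's splitting [Sn] gives a stable map $\Omega^2S^5\to S^6\cup_2e^7$ that is an isomorphism on $H_6$. It sends this adjoint to the bottom cell, on which $\eta$ and $\eta^2$ are nonzero.

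- **$m=6$, $k=5$.** The group $\pi_{11}(S^6)=\mathbb Z$ is detected by the Hopf invariant.

- **The remaining groups** $\pi_{12}(S^6)$, $\pi_{13}(S^7)$ and $\pi_{14}(S^7)$ inject into the stable stems.

*The cases $m\ge8$.* Here $k\in\{m-1,m\}$ and $k\not\equiv2\pmod4$. The pair $(\Omega^2S^m,S^{m-2})$ is $(2m-5)$-connected, and $n-2\le3m-8$. By the theorems of Blakers–Massey and Freudenthal,
$$\pi_{n-2}(\Omega^2S^m,S^{m-2})\cong\pi^s_{n-2}(\Omega^2S^m/S^{m-2}).$$
Negligibility therefore implies $x=E^2y$ with $y\in\pi_{n-2}(S^{m-2})$. The class $y$ is stably null.

Suppose $k=m-1$ and $m$ is even. The kernel of stabilization is then generated by $[\iota_m,\iota_m]$, which has Hopf invariant $\pm2$. Since $x$ is a suspension, $x=0$.

For the other cases, put $\mathcal G_j=\Omega^jS^j$, $\mathcal G=\operatorname{colim}\mathcal G_j$ and $\mathbb{RP}_j=\mathbb{RP}^\infty/\mathbb{RP}^{j-1}$. James's theorem [Ja] gives isomorphisms
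$$\pi_i(\mathcal G,\mathcal G_j)\cong\pi_i(O/O(j))\cong\pi^s_i(\mathbb{RP}_j)\qquad(i\le2j-3),$$
compatible with increasing $j$. Being stably null, $y\in\pi_k(\mathcal G_{m-2})$ is the boundary of a class in $\pi_{k+1}(\mathcal G,\mathcal G_{m-2})$. Also $k+1\le2(m-2)-3$. So it suffices to show that the collapse map
$$\pi^s_{k+1}(\mathbb{RP}_{m-2})\longrightarrow\pi^s_{k+1}(\mathbb{RP}_m)\tag{3}$$
is zero. Recall that the mod 2 cohomology generators satisfy $Sq^2a^i=\binom i2a^{i+2}$.

Suppose $k=m-1$ and $m\equiv1\pmod4$. The target of (3) is $\mathbb Z/2$, detected by $a^m$. In $\mathbb{RP}_{m-2}$ we have $a^m=Sq^2a^{m-2}$, so $a^m$ vanishes on spherical classes. Thus (3) is zero.

Suppose $k=m$. A class in the image of (3) has zero Hurewicz image. For odd $m$ this holds because $H_{m+1}(\mathbb{RP}_m;\mathbb Z)=0$. For $m\equiv0\pmod4$ that group is $\mathbb Z/2$, and $a^{m+1}=Sq^2a^{m-1}$ in $\mathbb{RP}_{m-2}$. So the only possible nonzero class in the image is $\eta$ on the bottom cell. There are two subcases.

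- If $m\equiv3\pmod4$, this class is zero, because $Sq^2a^m\ne0$.
- If $m\equiv0,1\pmod4$, this class does not lift to $\mathbb{RP}_{m-2}$. The $(m-1)$-skeleton of $\mathbb{RP}_{m-2}$ is $S^{m-2}\vee S^{m-1}$ or $S^{m-2}\cup_2e^{m-1}$, respectively. Since $Sq^2a^{m-2}\neq0$, the $m$-cell is attached by $(\eta,\pm2)$ or by $\eta$ on the bottom cell, respectively. Composing this attaching map with $\eta$ gives $\eta^2$ on the bottom cell, which is nonzero in both cases.

So (3) is zero. ∎

## 6. Proofs of the main results

Take $W$ and $\phi$ from Theorem C, and homotope $\phi$ to be based. Let $\beta\in\pi_{n-2}(W)$ be the class of the boundary. If $\phi^\flat\colon\Sigma^2W\to X$ is the adjoint of $\phi$, then
$$\alpha_L=\pm\phi^\flat_*(E^2\beta).\tag{4}$$

We use two observations.

**(i)** If $W$ is $R$-orientable, then $\beta$ has zero Hurewicz image in $\widetilde R_{n-2}(W)$.

Indeed, the boundary of a fundamental class of $(W,\partial W)$ is a fundamental class of $S^{n-2}$, and it maps to zero in $R_{n-2}(W)$. Its reduced part is a unit of $\pi_0R$ times the standard generator.

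**(ii)** Suppose the fibre of the unit $\mathbb S\to R$ has no homotopy below degree $d$, and $Z$ is $(b-1)$-connected. Then $\pi_i^s(Z)\to\widetilde R_i(Z)$ is injective for $i<d+b$.

This follows by smashing the fibre with $Z$. We may take $d=j$ for $MO\langle j\rangle$, and so $d=3$ for $MSpin$. After localization at $p$, we may take $d=2p-3$ for $H\mathbb Z$.

### Proof of Theorem B

If $\xi$ is $R$-orientable, so is $W$. By (i), the double adjoint $\pm\phi_*\beta$ of $\alpha_L$ has zero $R$-Hurewicz image. By (4), so does $\alpha_L$. If $X$ is stably polarizable, we may take $R=\mathbb S$. This proves part 1.

In parts 2 and 3, put $c=n-k-1$ and $Z=\Omega^2_0Y$. The space $Z$ is connected and $(c-2)$-connected. Apply (ii) with $R=MO\langle k+1\rangle$, $d=k+1$ and $b=\max(c-1,1)$. Since $d+b\ge n-1$, part 1 shows that $h_*\alpha_L$ is negligible. Part 3 now follows from Lemma 5.3.

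For part 2, let $y\in\pi_{n-2}(Z)$ be the double adjoint of $h_*\alpha_L$. The inequality $(p-1)n\ge p(k+1)$ says that $n\le pc$. The space $\Sigma^2Z$ is $c$-connected, and $y$ is stably null. By Lemma 5.1, $E^2y$ vanishes at $p$. Its image under the evaluation map $\Sigma^2Z\to Y$ is $h_*\alpha_L$. ∎

### Proof of Theorem A

1. Let $p>n/2$ be prime. The manifold $W$ is connected and orientable, and $n-2<2p-2$. By (i) and (ii), $\beta$ vanishes in $\pi^s_{n-2}(W)_{(p)}$. Apply Lemma 5.1 with $V=\Sigma^2W$ and $c=2$. By (4), $\alpha_L$ vanishes in $\pi_n(X)_{(p)}$. So it has finite order prime to $p$.

2. For $n=3$ this follows from part 1. For $n=4$, the manifold $W$ is an orientable $3$-manifold, hence spin. For $n=5$ it is spin by hypothesis. In both cases (i) and (ii), with $R=MSpin$, show that $\beta$ is stably null. Then $E^2\beta=0$, by Freudenthal's theorem if $n=4$ and by Lemma 5.2 if $n=5$. Now apply (4).

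3. We may assume $n\ge5$. Put $c=\lceil n/2\rceil+1$ and $k=n-c-1$. Since $\Omega^2_0X$ is $(c-2)$-connected and $k+1\le c-2$, the bundle $\xi$ has an $O\langle k+1\rangle$-structure. Also $n\ge2k+2$. Apply Theorem B(2) with $h=\mathrm{id}$. ∎

### Proof of Corollary D

Part (a) is Theorem A(2).

Part (b) is Theorem B(2) with $h=\mathrm{id}$ and $k=\lfloor n/2\rfloor-1$. For $T^*\mathbb{CP}^m$ we have $X\simeq\mathbb{CP}^{m-1}$, whose homotopy groups vanish in degrees $3,\dots,2m-2$.

In part (c), $X\simeq Q\setminus\{\mathrm{pt}\}$ is a wedge of $m$-spheres or is $S^a\vee S^b$. Apply Theorem B(3) with $h$ a homotopy equivalence and with $k=m$ or $k=\max(a,b)$.

For the isotopy statement, the Liouville flow identifies $X$ with the complement of the missed fibre. Both $L$ and the shifted cocore have zero class in $\pi_n(X)$, so their embeddings are homotopic with compact support. Haefliger's theorem ([Ha]; see [Dax] for the version relative to the boundary) says that homotopic embeddings of a compact $n$-manifold in a $d$-manifold are isotopic if $2d>3(n+1)$ and the maps are $(2n-d+2)$-connected. Apply it to the two discs cut out by a large Liouville domain in $X$. Here $d=2n$, $n\ge6$, and $X$ is $2$-connected, so both conditions hold. ∎
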